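\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\np}{np}
\DeclareMathOperator{\nj}{ni}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\sgr}{\underline{\mathrm{gr}}\,}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbf A}
\newcommand{\sC}{\mathscr C}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sU}{\mathscr U}
\newcommand{\HH}{\mathsf H}
\newcommand{\EE}{\mathsf E}
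\newcommand{\sh}[1]{\langle #1\rangle}

\title[The Auslander--Smal\o{} conjecture]{Graded Frobenius algebras and\\ the Auslander--Smal\o{} conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1981, Auslander and Smal\o{} developed Auslander--Reiten theory inside a functorially finite, extension-closed subcategory of a module category. They conjectured that such a subcategory has as many indecomposable Ext-projective modules as indecomposable Ext-injective modules. We prove this equality for all finite-dimensional algebras over an algebraically closed field of any characteristic. The proof passes to a graded Frobenius algebra and rests on a theorem about graded Cartan determinants. As a consequence, every contravariantly finite resolving subcategory over a self-injective algebra is thick, and a connected symmetric algebra has only the two trivial ones. This applies in particular to all finite-dimensional fractional Brauer configuration algebras of type S.
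\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a finite-dimensional algebra. In \cite{AS}, Auslander and Smal\o{} showed that a functorially finite subcategory $\sC$ of $\Lambda$-mod which is closed under extensions has almost split sequences. The roles of the projective and the injective modules are taken by the Ext-projective and the Ext-injective modules of $\sC$. Let $\np(\sC)$ and $\nj(\sC)$ be the numbers of indecomposable modules of these two kinds, up to isomorphism. Auslander and Smal\o{} conjectured that
$$\np(\sC)=\nj(\sC).$$
We refer to \cite{E} for a recent discussion. For $\sC=\Lambda$-mod the Nakayama functor gives a bijection. A general $\sC$ has no such functor, and the equality has been known mainly where a finite count or tilting theory is available.

\medskip
{\it The aim of this paper is to prove this equality for every finite-dimensional algebra over an algebraically closed field.}

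\medskip
We have two motivations. The first is the structure of self-injective algebras. Li and Liu \cite{LL} introduced fractional Brauer configuration algebras of type S, a large and mostly wild class of Frobenius algebras, together with the locally bounded Frobenius categories that cover them. One would like to know how the stable category of such an algebra can be divided by a hereditary cotorsion pair. For a self-injective algebra, the conjecture says precisely that the two halves of a complete hereditary cotorsion pair meet only in the projective modules.

The second motivation comes from the homological conjectures. If $\sC$ is resolving, its Ext-injective modules form a Wakamatsu tilting module $T$, and the conjecture says that $T$ has as many indecomposable summands as there are simple modules. This cannot be deduced from the self-orthogonality of $T$. The recent counterexample \cite{O} to the Auslander--Reiten conjecture on self-orthogonal modules produces a Wakamatsu tilting module with too many summands. Our theorem shows that the existence of approximations restores the count.

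The first step of the proof concerns an algebra of finite global dimension with a $\Z$-grading. Its graded Cartan determinant is $\pm q^\beta$ for some integer $\beta$, and we show that $\beta=0$. For positive gradings this is a result of Wilson \cite{Wi}. We need gradings that take both signs, for which there is no lowest term to look at. We express $\beta$ through a trace on the Hochschild complex and show that this trace $f$ satisfies a relation of the form $f=f-f$. In characteristic $p$ this alone gives only $p\mid\beta$. To obtain divisibility by every power of $p$, we lift the computation to Witt vectors by means of tensor powers indexed by $(\Z/p^r)^2$.

In the second step we apply this theorem to endomorphism algebras of graded modules over the trivial extension $A=R\ltimes DR$ of an algebra $R$. We deduce that every graded simple-minded system over $A$ has as many members as $R$ has simple modules.

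In the third step we realize $\sC$ as a resolving subcategory over an algebra $R$ with $\np(\sC)$ simple modules. We then construct a graded simple-minded system over $R\ltimes DR$ with $\nj(\sC)$ members. The construction is modelled on the stable equivalences of Wakamatsu \cite{Wa} and Wei \cite{We}.

Our results are the following. The ground field is algebraically closed.
\begin{itemize}
\item[(1)] If $\sC$ is functorially finite and closed under extensions, then $\np(\sC)$ is finite if and only if $\nj(\sC)$ is finite, and in this case they are equal (Theorem \ref{main}).
\item[(2)] The Ext-injective modules of a contravariantly finite resolving subcategory of $R$-mod are the modules in $\add T$, for a module $T$ with as many indecomposable summands as $R$ has simple modules (Theorem \ref{resolving}).
\item[(3)] A self-orthogonal generator $M$ is projective if ${}^\perp M$ is contravariantly finite. If ${}^\perp R$ is contravariantly finite, then every semi-Gorenstein-projective $R$-module is Gorenstein-projective (Corollary \ref{homological}).
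\item[(4)] Over a self-injective algebra, every contravariantly finite resolving subcategory is thick. Over a connected symmetric algebra, it consists either of the projective modules or of all modules (Corollary \ref{selfinj}).
\end{itemize}
For commutative algebras, the last assertion is the Artinian case of a theorem of Takahashi \cite{T}. We do not treat Artin algebras over other base rings. Nor do we decide whether the common value in (1) can be infinite; it is finite in the situation of (2).

The table compares (1) with the main cases known before.

\medskip
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
the subcategory $\sC$ & source of the equality & reference\\
\hline
of finite type & counting almost split sequences & \cite{AS}\\
\hline
a torsion class & tilting over a factor algebra & \cite{Sm,AIR}\\
\hline
resolving, of finite proj.\ dimension & $T$ is a tilting module & \cite{AR,Ri}\\
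\hline
arbitrary & graded Cartan determinants & Theorem \ref{main}\\
\hline
\end{tabular}
\end{center}

\medskip
Section 2 collects what we need about approximations. Sections 3, 4 and 5 carry out the three steps. Section 6 contains the applications, including those to fractional Brauer configuration algebras.

\section{A short review of approximations and Ext-projective modules}

Throughout, $k$ is an algebraically closed field and $D=\Hom_k(-,k)$. Unless stated otherwise, algebras are finite-dimensional over $k$ and modules are finitely generated left modules. Subcategories are full and closed under isomorphisms, finite direct sums and direct summands. We write $|M|$ for the number of non-isomorphic indecomposable summands of $M$, and $\nu$ for the Nakayama functor. The symbols $\sX^\perp$ and ${}^\perp\sX$ refer to the vanishing of $\Ext^i$ for all $i>0$.

\begin{Def}
Let $\sC$ be a subcategory of $\Lambda$-mod.
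\begin{itemize}
\item[(1)] $\sC$ is \emph{contravariantly finite} if every module $Z$ has a right $\sC$-approximation, that is, if the functor $\Hom(-,Z)$ on $\sC$ is finitely generated. \emph{Covariantly finite} is the dual notion, and \emph{functorially finite} means both.
\item[(2)] $\sC$ is \emph{resolving} if it contains $\Lambda$ and is closed under extensions and kernels of epimorphisms. \emph{Coresolving} is the dual notion.
\item[(3)] A module $P\in\sC$ is \emph{Ext-projective} if $\Ext^1(P,\sC)=0$. \emph{Ext-injective} is the dual notion.
\item[(4)] An Ext-projective module $P$ is a \emph{projective generator} of $\sC$ if every $C\in\sC$ fits into an exact sequence $0\to C'\to P'\to C\to0$ with $P'\in\add P$ and $C'\in\sC$.
\end{itemize}
\end{Def}

\begin{Prop}[{\cite[Section 3]{AR}, \cite{KS}}]\label{facts}
Let $\sX$ be a contravariantly finite resolving subcategory of $R$-mod and let $\sY=\sX^\perp$.
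\begin{itemize}
\item[(1)] $\sY$ is coresolving and covariantly finite, and $\sX={}^\perp\sY$. Every module $Z$ fits into exact sequences
$$0\to Y\to X_Z\to Z\to0,\qquad 0\to Z\to Y'\to X'\to0$$
with $X_Z,X'\in\sX$ and $Y,Y'\in\sY$.
\item[(2)] Given an exact sequence $0\to Z'\to Z\to Z''\to0$ and sequences of the first kind for $Z'$ and $Z''$, there is one for $Z$ which completes them to an exact $3\times3$ diagram. In particular, every module in $\sX$ is a summand of a module filtered by the $X_L$ with $L$ simple.
\item[(3)] $\sY$ is also contravariantly finite.
\end{itemize}
\end{Prop}

Part (3) is the theorem of Krause and Solberg that a covariantly finite coresolving subcategory is contravariantly finite. The next three lemmas are known, and we include the short proofs.

\begin{Lem}\label{enough}
Let $\sC$ be covariantly finite and closed under extensions. Then every $C\in\sC$ fits into an exact sequence $0\to C'\to P\to C\to0$ in $\sC$ with $P$ Ext-projective.
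\end{Lem}

\begin{proof}
Push out the projective cover sequence of $C$ along a left $\sC$-approximation of $\Omega C$. This gives a sequence $\xi\colon 0\to C'\to P\to C\to0$ in $\sC$ for which $\Hom(C',-)\to\Ext^1(C,-)$ is surjective on $\sC$. Choose such a sequence with $\dim C'$ minimal. By Fitting's lemma, every endomorphism of $C'$ fixing $\xi$ is invertible. Moreover $\Ext^1(P,-)\to\Ext^1(C',-)$ is injective on $\sC$.

Let $0\to C_1\to E\to P\to0$ be exact with $C_1\in\sC$, and let $C''\subseteq E$ be the preimage of $C'$. The sequence $0\to C''\to E\to C\to0$ is induced from $\xi$ by a map $C'\to C''$. The composite $C'\to C''\to C'$ fixes $\xi$, so $C''\to C'$ splits. By the injectivity above, $E\to P$ splits.
\end{proof}

\begin{Lem}\label{embed}
Let $\sC$ be contravariantly finite and closed under extensions, with a projective generator $P$. Put $R=\End(P)^{op}$. Then $F=\Hom(P,-)$ is an exact equivalence from $\sC$ onto a contravariantly finite resolving subcategory of $R$-mod, and it is bijective on $\Ext^1$.
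\end{Lem}

\begin{proof}
The functor $F$ turns resolutions by $\add P$ with kernels in $\sC$ into projective resolutions. So it is fully faithful and bijective on $\Ext^1$. Its image contains $R$ and is closed under extensions, summands and syzygies, and is therefore resolving.

The injective $R$-modules are the $D\Hom(P',P)$ with $P'\in\add P$, and $\Hom_R(FC,D\Hom(P',P))\cong D\Hom(P',C)$. Let $Z$ be an $R$-module. An injective copresentation of $Z$ shows that $C\mapsto\Hom_R(FC,Z)$ is the restriction to $\sC$ of the kernel of a morphism $D\Hom(P^0,-)\to D\Hom(P^1,-)$. These two functors on $\Lambda$-mod are finitely presented, hence so is the kernel. Since $\sC$ is contravariantly finite, the restriction is finitely generated.
\end{proof}

\begin{Lem}\label{finite}
In the situation of Proposition \ref{facts}, the Ext-injective modules of $\sX$ are the modules in $\sX\cap\sY$, and $\sX\cap\sY=\add T$ for some module $T$.
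\end{Lem}

\begin{proof}
The first claim holds because $\sX$ is closed under syzygies. For each simple module $L$, embed $X_L$ into some $T_L\in\sX\cap\sY$ with cokernel in $\sX$, and let $T=\bigoplus T_L$. By the horseshoe lemma and Proposition \ref{facts}(2), every module of $\sX$ embeds into a module of $\add T$ with cokernel in $\sX$. For a module of $\sX\cap\sY$ this embedding splits.
\end{proof}

\section{Graded Cartan determinants}

Let $\Gamma=\bigoplus_{w\in\Z}\Gamma_w$ be a basic graded algebra. Its radical is homogeneous, and it has a complete set $e_1,\dots,e_n$ of orthogonal primitive idempotents of degree zero \cite{GG}. Its graded Cartan matrix is
$$C_\Gamma(q)=\Big(\sum_w\dim(e_i\Gamma_we_j)\,q^w\Big)_{i,j}.$$

\begin{Thm}\label{cartan}
If $\Gamma$ has finite global dimension, then $\det C_\Gamma(q)=\pm1$.
\end{Thm}

The proof occupies this section. In characteristic zero the group $G$ below is trivial, Subsection \ref{lift} is not needed up to Lemma \ref{diag}, and all twists disappear. The reader may wish to follow that case first.

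\subsection{The covering}

Let $I=\{1,\dots,n\}\times\Z$, and call $|(i,a)|=a$ the \emph{height} of $(i,a)$. An \emph{$I$-space} is a family $U=({}_xU_y)_{x,y\in I}$ of finite-dimensional vector spaces which vanish when the heights of $x$ and $y$ differ by more than some constant. The product of $I$-spaces is ${}_x(UU')_z=\bigoplus_y{}_xU_y\otimes{}_yU'_z$, and its unit is denoted by $\mathbf1$. The covering $\hat\Gamma$, given by ${}_{(i,a)}\hat\Gamma_{(j,b)}=e_i\Gamma_{a-b}e_j$, is an algebra in $I$-spaces. It is the direct sum of $\mathbf 1$ and a nilpotent ideal, its radical.

The minimal projective resolution of $\Gamma$ as a graded bimodule is bounded \cite{H}, and it splits on either side. It lifts to a bounded complex of bimodules
$$Q_i=\hat\Gamma U_i\hat\Gamma\quad(i\ge0),\qquad U_0=\mathbf1,$$
such that the multiplication $Q\to\hat\Gamma$ is a homotopy equivalence of left modules and of right modules. Put
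$$C_{xy}=\dim{}_x\hat\Gamma_y,\qquad \Delta_{xy}=\sum_i(-1)^i\dim{}_x(U_i)_y.$$
Reducing $Q$ modulo the radical on one side gives $C\Delta=\Delta C=1$. So $C_\Gamma(q)$ is invertible over $\Z[q^{\pm1}]$, and $\det C_\Gamma(q)=\pm q^\beta$ for some $\beta\in\Z$.

Let $\vartheta(x)=1$ if $|x|\ge0$, and $\vartheta(x)=0$ otherwise. Then
\begin{equation}\label{beta}
\beta=\sum_{x,y\in I}C_{xy}\Delta_{yx}\big(\vartheta(x)-\vartheta(y)\big).
\end{equation}
Indeed, summing $\vartheta(x)-\vartheta(y)$ over all simultaneous translates of $x$ and $y$ gives $|x|-|y|$. Hence the right side is the constant term of $\operatorname{tr}\big(qC_\Gamma'(q)C_\Gamma(q)^{-1}\big)=q\frac{d}{dq}\log\det C_\Gamma(q)=\beta$.

\subsection{A lift to Witt vectors}\label{lift}

If $k$ has characteristic $p>0$, let $W$ be the ring of Witt vectors of $k$ and let $m$ be any power of $p$. If $k$ has characteristic zero, let $W=k$, $p=0$ and $m=1$. In both cases let $G=(\Z/m)^2$, written multiplicatively. We will show that
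\begin{equation}\label{goal}
\beta\in p|G|\,W.
\end{equation}
Since $m$ is arbitrary, this gives $\beta=0$.

The group $G$ acts on $I^G$ by $(gx)_\gamma=x_{g\gamma}$. The \emph{distance} between $x,y\in I^G$ is $\max_\gamma\big||x_\gamma|-|y_\gamma|\big|$. Let $\mathcal M$ be the following additive category. An object is a family $({}_xU_y)_{x,y\in I^G}$ of free $W$-modules of finite rank, vanishing for large distance, together with a compatible action of $G$. A morphism is an equivariant family of linear maps, taken modulo the \emph{negligible} ones. These are the maps
$$p\sum_{\gamma\in G}\gamma F\gamma^{-1},$$
where $F$ is an arbitrary family of linear maps. The product of objects is defined as for $I$-spaces.

A negligible map remains negligible when it is composed or tensored with an equivariant map, or when one of its tensor factors is contracted against a dual basis. Since $G$ is abelian, its elements act as equivariant maps. Hence the usual computations with elements and dual bases are valid for algebras and modules in $\mathcal M$, provided equalities are read modulo negligible maps. We use this convention throughout.

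For an $I$-space $U$ with a chosen basis, let $\tilde U$ be the free $W$-module on that basis. Define
$$N(U)=\tilde U^{\otimes G},\qquad {}_xN(U)_y=\bigotimes_{\gamma\in G}{}_{x_\gamma}\tilde U_{y_\gamma}.$$
For a map $F$ of $I$-spaces, choose a lift $\tilde F$ and put $N(F)=\tilde F^{\otimes G}$. For cyclic groups, this construction underlies Kaledin's polynomial Witt vectors \cite{Ka}.

\begin{Lem}
$N$ is a monoidal functor from $I$-spaces to $\mathcal M$. It is not additive in general.
\end{Lem}

\begin{proof}
It suffices to see that $N(F)$ does not depend on the lift. We have
$$(\tilde F+pF')^{\otimes G}-\tilde F^{\otimes G}=\sum_{\emptyset\ne Z\subseteq G}p^{|Z|}F_Z,$$
where $F_Z$ has the factor $F'$ at the places in $Z$ and $\tilde F$ elsewhere. The stabilizer $K$ of $Z$ is a $p$-group of order at most $|Z|$, so $p|K|$ divides $p^{|Z|}$. The orbit of $Z$ contributes $(p^{|Z|}/|K|)\sum_\gamma\gamma F_Z\gamma^{-1}$, which is negligible.
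\end{proof}

So $\A=N(\hat\Gamma)$ is an associative algebra in $\mathcal M$. Choose a basis of $\hat\Gamma$ which contains the idempotents and is adapted to the powers of the radical. Lift the structure constants $0$ and $1$ to $0$ and $1$. Every basis vector of $\A$ then has a \emph{length}, namely the sum of the radical depths of its factors. The action of $G$ preserves length. A product of basis vectors of lengths $a$ and $b$ is a combination of basis vectors of length at least $a+b$. Let $J$ be the span of the basis vectors of positive length. Then $\A=\mathbf1\oplus J$, and ${}_x\A_y\subseteq J$ for $x\ne y$.

\begin{Lem}\label{resolution}
There is a bounded complex $(P,d)$ of bimodules $P_j=\A V_j\A$ in $\mathcal M$, with $V_0=\mathbf1$, such that the multiplication $\varepsilon\colon P\to\A$ is a homotopy equivalence of left modules and of right modules. The object $V_j$ has a basis, permuted by $G$, which consists of the families $(Z_\gamma,u_\gamma)_{\gamma\in G}$ where the $Z_\gamma$ are sets with union $\{1,\dots,j\}$ and $u_\gamma$ is a basis vector of $U_{|Z_\gamma|}$.
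\end{Lem}

\begin{proof}
We use the method of Dold and Puppe \cite{DP}. The simplicial bimodule associated with $Q$ has $j$-th term $\hat\Gamma\big(\bigoplus_{Z\subseteq\{1,\dots,j\}}U_{|Z|}\big)\hat\Gamma$. Its $t$-th degeneracy, for $1\le t\le j$, is the inclusion of the summands with $t\notin Z$. Apply $N$. The degenerate part of the result is the direct summand indexed by the families $(Z_\gamma)$ which do not cover $\{1,\dots,j\}$. Let $P$ be the normalized complex, that is, the quotient by this summand. It has the stated form, and it is bounded because $Q$ is.

Chain homotopies correspond to simplicial homotopies, and these are preserved by every functor. So $\varepsilon$ is a homotopy equivalence on either side.
\end{proof}

From now on $P\otimes P$ means $P\otimes_\A P$. We use the Koszul sign rule and write $[d,F]=dF-(-1)^{|F|}Fd$. Let $\pi_1=1\otimes\varepsilon$ and $\pi_2=\varepsilon\otimes1$ be the two maps $P\otimes P\to P$.

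\begin{Lem}\label{diag}
There are bimodule maps $\delta\colon P\to P\otimes P$ of degree $0$ and $\eta\colon P\otimes P\to P$ of degree $1$ such that
$$[d,\delta]=0,\qquad\pi_1\delta=\pi_2\delta=1,\qquad[d,\eta]=\pi_1-\pi_2.$$
\end{Lem}

\begin{proof}
Both $P$ and $P\otimes P$ are complexes of free bimodules which are homotopy equivalent to $\A$ in $\mathcal M$. The comparison theorem gives $\eta$. It also gives a chain map $\delta_0$ with $\pi_i\delta_0=1+[d,s_i]$ for some $s_1,s_2$ of degree $1$. Let $e=1\otimes1\in P_0$, and define a bimodule map $s$ on generators $v\in V$ by $s(v)=s_1(v)\otimes e+e\otimes s_2(v)$. Since $\varepsilon s_i=0$, we have $\pi_is=s_i$. Take $\delta=\delta_0-[d,s]$.
\end{proof}

\subsection{Twisted traces}

Let $g\in G$. For a free bimodule $M=\A U\A$ put
$$\sh M_g=\bigoplus_{x\in I^G}{}_x(\A U)_{gx}.$$
An element $a\otimes u\otimes b\in{}_xM_{gx}$ has the class $[a\otimes u\otimes b]=g^{-1}(b)a\otimes u$ in $\sh M_g$. Thus $\sh M_g$ is the quotient of $\bigoplus_x{}_xM_{gx}$ by the relations $[a\mu]=[\mu\,g(a)]$. A bimodule map $F$ induces the map $[\mu]\mapsto[F\mu]$, again denoted by $F$. The rotation
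$$\rho\colon\sh{P\otimes P}_g\to\sh{P\otimes P}_g,\qquad[\mu\otimes\mu']\mapsto(-1)^{|\mu||\mu'|}[\mu'\otimes g(\mu)]$$
is a chain map, and it satisfies
\begin{equation}\label{rot}
\pi_1\rho=\pi_2,\qquad\pi_2\rho=g\pi_1.
\end{equation}

The summand indexed by $x$ is said to be at \emph{position} $x$. By an \emph{operator} between such modules we mean an equivariant linear map which moves positions by a bounded distance. Negligible operators are defined as before, with $F$ moving positions by a bounded distance. All the maps above are operators. So is the action of $g$ on $\sh M_g$, since only positions $x$ at bounded distance from $gx$ occur there.

Call an operator, or a bimodule map, \emph{small} if it vanishes at all positions (respectively, on all generators) for which $\min_\gamma|x_\gamma|$ lies outside some finite interval. Small operators form an ideal.

Suppose that $g$ and $h$ generate $G$, and let $F$ be a small operator of degree $0$ on $\sh M_g$, where $M$ is a bounded complex. A diagonal entry of $hF$ at position $x$ can be nonzero only if $x$ is at bounded distance from both $gx$ and $hx$. Then all the heights $|x_\gamma|$ are within a bounded distance of each other, and their minimum is bounded. This leaves finitely many $x$. So the supertrace $\str_g(hF)$ is a finite sum.

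If $F$ is small and negligible, we may write $F=p\sum\gamma F'\gamma^{-1}$ with $F'$ small, by multiplying with a $G$-invariant cut-off function. Then $\str_g(hF)=p|G|\str_g(hF')$. We therefore regard all supertraces as elements of $W/p|G|W$. If $F$ or $F'$ is small, then interchanging two finite sums gives
\begin{equation}\label{cyc}
\str(hFF')=(-1)^{|F||F'|}\str(hF'F).
\end{equation}
In particular $\str_g(h[d,F])=0$ for small $F$.

\begin{Lem}\label{radical}
Let $F\colon P\to P$ be a small bimodule map of degree $0$ with $F(V)\subseteq JV\A$. Then $\str_g(hF)=0$.
\end{Lem}

\begin{proof}
On a basis vector $c\otimes v$ of $\sh P_g$, the operator $hF$ strictly raises the length of $c$.
\end{proof}

We next define a partial trace. Let $\phi$ be a homogeneous bimodule endomorphism of $P\otimes P$, and let $\mu\in{}_xP_{gx}$ be homogeneous. The left module $\bigoplus_y{}_yP_x$ is free on the basis $(b_i)$ of $\bigoplus_y{}_y(V\A)_x$. Write
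$$\phi(b_i\otimes\mu)=\sum_j\mu_{ij}\otimes g(b_j),\qquad\text{and put}\qquad\Tr(\phi)[\mu]=\sum_i(-1)^{|b_i|(1+|\mu|)}[\mu_{ii}].$$
Let $\bar X_g$ be the subcomplex of $\sh P_g$ obtained by replacing $\A$ with $J$ in degree $0$. It is a subcomplex because $\varepsilon d=0$.

\begin{Lem}\label{partial}
\begin{itemize}
\item[(1)] $\Tr(\phi)$ is an operator on $\sh P_g$. We have $\Tr[d,\phi]=[d,\Tr\phi]$, and $\Tr((F\otimes1)\phi)=F\Tr(\phi)$ for every bimodule map $F$.
\item[(2)] $\Tr(\delta\pi_2)=1$, and $\Tr(\delta\pi_1)$ vanishes on $\bar X_g$.
\item[(3)] If $g,h$ generate $G$ and $\phi$ is small of degree $0$, then
$$\str_g\big(h\Tr(\phi)\big)=\str_{gh}\big(g^{-1}\rho\,\phi\big),$$
where the right side is computed on $\sh{P\otimes P}_{gh}$.
\end{itemize}
\end{Lem}

\begin{proof}
(1) The formula is the Hattori--Stallings trace, twisted by $g$, of the left linear map $b\mapsto\phi(b\otimes\mu)$. By the relations $[a\mu']=[\mu'g(a)]$, a left linear map can be moved from the first factor of the source to the second factor of the target without changing this trace, up to the Koszul sign. For right multiplication by $a\in\A$, this shows that $\Tr(\phi)$ respects the relations of $\sh P_g$. For $d$, it shows that $\Tr((1\otimes d)\phi)=(-1)^{|\phi|}\Tr(\phi(d\otimes1))$. The definition gives directly $\Tr((F\otimes1)\phi)=F\Tr(\phi)$ and $\Tr(\phi(1\otimes d))=\Tr(\phi)d$. Together these prove (1).

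(2) For $\phi=\delta\pi_2$ we have $\phi(b_i\otimes\mu)=\varepsilon(b_i)\delta(\mu)$. So only the $b_i=1\otimes c_i$ in $P_0$ contribute. Let $\sum_i\mu_i\otimes g(b_i)$ be the component of $\delta(\mu)$ in $P\otimes P_0$. Then
$$\Tr(\phi)[\mu]=\sum_i[c_i\mu_i]=\sum_i[\mu_i\,g(c_i)]=[\pi_1\delta\mu]=[\mu].$$
For $\phi=\delta\pi_1$ and $b_i=v\otimes c$ we have $\phi(b_i\otimes\mu)=\delta(v)\,c\,\varepsilon(\mu)$. This vanishes if $|\mu|>0$. If $\varepsilon(\mu)\in J$, then its last tensor factor is longer than $c$, so $\mu_{ii}=0$.

(3) On the generators $V\A V$ of $P\otimes P$ write
$$\phi(v\otimes z\otimes v')=\sum a\otimes w'\otimes y\otimes w\otimes b,$$
with $v,v',w,w'\in V$ and $z,a,y,b\in\A$. We claim that both sides are equal to the trace of
\begin{equation}\label{torus}
v\otimes z\otimes v'\longmapsto\sum g^{-1}(w)\otimes g^{-1}(b)\cdot hg^{-1}(y)\cdot h(a)\otimes h(w'),
\end{equation}
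the diagonal entry at $v\otimes z\otimes v'$ being counted with the sign $(-1)^{|v|+|v'|+|v||v'|}$.

For the left side, take $\mu=c\otimes v'\otimes1$ and $b_i=v\otimes c'$, so that $z=c'c$. The element $\mu_{ii}$ collects the terms with $w\otimes b=g(v\otimes c')$, and such a term contributes $hg^{-1}(y)h(a)\otimes h(w')$ to $h[\mu_{ii}]$. So the left side is the signed trace of
$$v\otimes c'\otimes c\otimes v'\longmapsto\sum g^{-1}(w)\otimes g^{-1}(b)\otimes hg^{-1}(y)h(a)\otimes h(w').$$
This map begins with the multiplication $c'\otimes c\mapsto z$. Moving that multiplication to the end gives \eqref{torus}.

For the right side, $g^{-1}\rho\phi$ sends the basis vector $c\otimes v\otimes z\otimes v'$ of $\sh{P\otimes P}_{gh}$ to
$$\sum(-1)^{|w||w'|}\,g^{-1}(y)\otimes g^{-1}(w)\otimes g^{-1}(b)h(c)h(a)\otimes h(w').$$
Taking the trace over the first factor substitutes $g^{-1}(y)$ for $c$, which again gives \eqref{torus}. The signs agree in both cases.
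\end{proof}

\begin{Rem}
Both sides of (3) evaluate the same diagram on a torus, cut along two different circles. It is a chain-level form of the symmetry of iterated traces \cite{CP}. Relation \eqref{manin} below has the shape of Manin's three-term relation for modular symbols, and was suggested by Mumford's relation on the moduli of elliptic curves. The contractibility of $\bar X_g$ for $g=1$ is the known vanishing of reduced Hochschild homology in finite global dimension, which goes back to Lenzing \cite{Le}.
\end{Rem}

\subsection{Proof of Theorem \ref{cartan}}

Put $H=-\Tr(\delta\eta)$. By Lemmas \ref{diag} and \ref{partial}, we have $[d,H]=1$ on $\bar X_g$.

Let $\theta(x)=\prod_\gamma\vartheta(x_\gamma)$ for $x\in I^G$. This function is $G$-invariant. Define bimodule endomorphisms $\theta_1,\theta_2$ of $P$, which need not commute with $d$, by
$$\theta_1(v)=\theta(x)v,\qquad\theta_2(v)=\theta(y)v\qquad(v\in{}_xV_y).$$
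Let $\ell=[d,\theta_1]$. If $dv=\sum a\otimes v'\otimes b$ with $a\in{}_x\A_{x'}$, then
$$\ell(v)=\sum\big(\theta(x)-\theta(x')\big)\,a\otimes v'\otimes b.$$
So $\ell$ is small, $\ell(V)\subseteq JV\A$, and $[d,\ell]=0$. In particular $\ell$ maps $\sh P_g$ into $\bar X_g$. For a generating pair $g,h$ of $G$ define
$$f(g,h)=\str_g(h\ell H).$$
All operators whose traces we take on $\sh P_g$ in Steps 1 and 3 have image in $\bar X_g$, so we may compute on $\bar X_g$.

\medskip
{\it Step 1: $f(g,h)$ does not depend on the generating pair.}

Let $B$ be any operator of degree $1$ on $\bar X_g$. Then $[d,BH]=[d,B]H-B$, and $\ell[d,BH]=-[d,\ell BH]$. By \eqref{cyc},
\begin{equation}\label{homotopy}
\str_g(h\ell B)=\str_g(h\ell\,[d,B]\,H).
\end{equation}
In particular, $f(g,h)$ can be computed with any contraction of $\bar X_g$ in place of $H$.

An automorphism $\sigma$ of $G$ permutes the tensor factors of $\A$ and of $V$. This permutation commutes with the multiplication, with $d$ and with $\theta$, and it conjugates the action of $G$ by $\sigma$. So it carries a contraction of $\bar X_g$ to one of $\bar X_{\sigma g}$, and $f(\sigma g,\sigma h)=f(g,h)$. The automorphisms of $(\Z/m)^2$ act transitively on generating pairs.

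\medskip
{\it Step 2: $f(g,h)=0$.}

By Lemma \ref{partial}(1) and (3), and then by \eqref{cyc},
$$f(g,h)=-\str_{gh}\big(g^{-1}\rho(\ell\otimes1)\delta\eta\big)=\str_{gh}\big(g^{-1}\eta\rho(\ell\otimes1)\delta\big).$$
Let $\kappa=(\theta_1\otimes1)\delta-\delta\theta_1$. As for $\ell$, the map $\kappa$ is small and $\kappa(V)\subseteq JV\A V\A$. We have $(\ell\otimes1)\delta=\delta\ell+[d,\kappa]$, which splits $f(g,h)$ into two terms.

By \eqref{cyc} and \eqref{rot}, the term containing $[d,\kappa]$ equals
$$\str_{gh}\big(g^{-1}(\pi_1-\pi_2)\rho\kappa\big)=\str_{gh}(g^{-1}\pi_2\kappa)-\str_{gh}(h\,\pi_1\kappa).$$
Both summands vanish by Lemma \ref{radical}.

The other term is $\str_{gh}(g^{-1}B\ell)=-\str_{gh}(g^{-1}\ell B)$, where $B=\eta\rho\delta$. By \eqref{rot}, on $\sh P_{gh}$ we have
$$[d,B]=(\pi_1-\pi_2)\rho\delta=\pi_2\delta-gh\,\pi_1\delta=1-gh.$$
Now \eqref{homotopy} gives
\begin{equation}\label{manin}
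f(g,h)=f(gh,h)-f(gh,g^{-1}).
\end{equation}
All three pairs generate $G$. By Step 1 the three values are equal, so they are zero.

\medskip
{\it Step 3: comparison with $\beta$.}

Steps 1 and 2 apply equally to the opposite algebra of $\hat\Gamma$, with the same heights and the same resolution. Passing to the opposite algebra interchanges $\theta_1$ and $\theta_2$. The map $c\otimes v\mapsto v\otimes g(c)$ identifies $\bar X_g$ with the complex $\bar X_{g^{-1}}$ of the opposite algebra. Since any contraction may be used, we obtain $\str_g(h[d,\theta_2]H)=0$ as well.

The map $u=\theta_1-\theta_2$ is small and vanishes on $P_0$. On $\bar X_g$ we have $[d,uH]=[d,u]H+u$. Hence
\begin{equation}\label{zero}
\str_g(hu)=-\str_g(h[d,u]H)=0\quad\text{in }W/p|G|W.
\end{equation}

We now compute this trace directly. Consider a basis vector $c\otimes v$ with $c\in{}_x\A_y$ and $v\in{}_yV_{gx}$. The operator $u$ multiplies it by $\theta(y)-\theta(x)$. The element $h$ permutes the basis. The fixed vectors are the families which are constant on the cosets of the subgroup generated by $h$. These cosets are represented by the $g^t$ with $t\in\Z/m$.

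Fix integers $i_t\ge0$, and let $c_j$ be the number of families of sets $Z_t$ with $|Z_t|=i_t$ and union $\{1,\dots,j\}$. Then $\prod_t\binom z{i_t}=\sum_jc_j\binom zj$ as polynomials in $z$. Setting $z=-1$ gives $\sum_j(-1)^jc_j=\prod_t(-1)^{i_t}$. By the description of $V$ in Lemma \ref{resolution},
$$\str_g(hu)=\sum_{x,y\in I^m}\Big(\prod_t\vartheta(y_t)-\prod_t\vartheta(x_t)\Big)\prod_tC_{x_ty_t}\Delta_{y_tx_{t+1}}.$$
Let $\Theta$ be the diagonal matrix with entries $\vartheta(x)$. Using $C\Delta=\Delta C=1$ and \eqref{beta}, the sum is
$$\sum_{x\in I}\big((C\Theta\Delta)^m-(\Theta C\Delta)^m\big)_{xx}=\sum_{x\in I}(C\Theta\Delta-\Theta)_{xx}=-\beta.$$
Together with \eqref{zero}, this proves \eqref{goal} and the theorem.\qed

\section{Graded simple-minded systems over trivial extensions}

Let $A$ be a basic graded self-injective algebra. We write $\mathrm{gr}\,A$ for the category of graded modules with maps of degree zero, and $\sgr A$ for its stable category. The latter is triangulated with suspension $[1]=\Omega^{-1}$. The grading shift is given by $Z\sh1_i=Z_{i-1}$. An indecomposable graded module is indecomposable as a module, and its grading is unique up to shift \cite{GG}.

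Let $a_i$ be the degree of the socle of $Ae_i$, and put $a(A)=\sum_ia_i$. There is a permutation $i\mapsto i'$ with $\nu(Ae_i)\cong Ae_{i'}\sh{-a_{i'}}$.

\begin{Prop}\label{parameter}
Let $A$ and $B$ be basic graded self-injective algebras. If there is a $k$-linear triangle equivalence $\sgr A\simeq\sgr B$ commuting with $\sh1$, then $a(A)=a(B)$.
\end{Prop}

\begin{proof}
Let $X_1,\dots,X_s$ be indecomposable objects of $\sgr A$, no two of which are isomorphic up to shift, and let $X=\bigoplus X_j$. For $Z=Z_0$ in $\sgr A$, form triangles
$$Z_{i+1}\to X^i\to Z_i\to Z_{i+1}[1],$$
where $X^i\to Z_i$ is a minimal right approximation by sums of shifts of the $X_j$. Call $X$ \emph{good} if, for every $Z$, we have $Z_i=0$ for large $i$. In that case put $\ind Z=\sum(-1)^iX^i$. This is an element of the free $\Z[q^{\pm1}]$-module on the $X_j$, where $q$ acts as $\sh1$.

Let $\Gamma=\End_A(A\oplus X)^{op}$, a basic graded algebra. After adding projective summands to the $X^i$, the triangles give a projective resolution of the graded $\Gamma$-module $\Hom_A(A\oplus X,Z)$. The second syzygy of every graded $\Gamma$-module has this form, up to projective summands. So $X$ is good if and only if $\Gamma$ has finite global dimension. By Auslander's theorem \cite{A}, the non-projective indecomposable summands of the modules $A/\mathrm{rad}^iA$ give a good $X$.

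We claim that, for every good $X$,
\begin{equation}\label{formula}
\det(X_j\mapsto\ind\tau X_j)=\pm q^{a(A)}.
\end{equation}
Goodness, $\ind$ and the Auslander--Reiten translate $\tau$ depend only on the triangulated category $\sgr A$ with its shift. So the claim proves the proposition.

Let $K$ be the free $\Z[q^{\pm1}]$-module on the $Ae_i$ and the $X_j$. It carries the sesquilinear form
$$(Y,Z)=\sum_w\dim\Hom_{\mathrm{gr}A}(Y\sh w,Z)\,q^w,$$
whose Gram matrix is $C_\Gamma(q)$. Define a linear map $\Phi\colon K\to K$ by $(Z,\Phi Y)(q)=(Y,Z)(q^{-1})$. By Theorem \ref{cartan},
$$\det\Phi=\det C_\Gamma(q^{-1})/\det C_\Gamma(q)=1.$$

For projective $P$ we have $\Phi P=\nu P$. So $\Phi$ preserves the span $K'$ of the $Ae_i$, and its determinant on $K'$ is $\pm q^{-a(A)}$. A minimal graded projective presentation $P^1\to P^0\to X_j\to0$ gives an exact sequence
$$0\to\Hom(-,\tau X_j)\to\Hom(-,\nu P^1)\to\Hom(-,\nu P^0)\to D\Hom(X_j,-)\to0.$$
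Hence $\Phi X_j\equiv\ind\tau X_j$ modulo $K'$. This proves \eqref{formula}.
\end{proof}

The following is the graded form of a notion of Koenig and Liu \cite{KL}.

\begin{Def}
Objects $L_1,\dots,L_t$ of $\sgr A$ form a \emph{graded simple-minded system} if
\begin{itemize}
\item[(1)] $\sHom(L_i,L_j\sh w)$ is $k$ for $i=j$ and $w=0$, and is zero otherwise;
\item[(2)] every object of $\sgr A$ is an iterated extension of objects $L_i\sh w$.
\end{itemize}
\end{Def}

\begin{Lem}\label{realize}
Let $L_1,\dots,L_t$ be a graded simple-minded system in $\sgr A$. Then there are a basic graded self-injective algebra $B$ with $t$ simple modules, none of them projective, and a $k$-linear triangle equivalence $\sgr B\simeq\sgr A$ commuting with $\sh1$.
\end{Lem}

\begin{proof}
Identify $\sgr A$ with the homotopy category of acyclic complexes of graded projective modules. Let $\mathcal C$ be the dg category whose objects are the complexes $L_i\sh w$. Define a dg subcategory $\mathcal E$ of $\mathcal C$ with the same objects as follows. It is zero in negative cohomological degrees and is spanned by the identities in degree $0$. In degree $1$ it is a complement of the coboundaries, chosen invariantly under $\sh1$. In degrees at least $2$ it equals $\mathcal C$. By condition (1), the inclusion $\mathcal E\to\mathcal C$ is bijective on $H^i$ for $i\ge0$.

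Let $\mathcal D$ be the homotopy category of one-sided twisted complexes over $\mathcal E$. Totalization gives a triangle functor $\Psi\colon\mathcal D\to\sgr A$ which commutes with $\sh1$. The objects $L_i\sh w$ generate $\mathcal D$. They are orthogonal bricks in $\mathcal D$ and have no extensions of negative degree. By \cite[Section 3.2]{RR}, their extension closure $\mathcal H$ is the heart of a bounded t-structure, and it is a length category in which they are the simple objects.

For $Y,Z\in\mathcal H$, the cone of the map induced by $\Psi$ on the complex of morphisms from $Y$ to $Z$ has cohomology only in negative degrees. This holds for simple objects and passes to extensions. Therefore
$$\Ext^1_{\mathcal H}(Y,Z)\cong\sHom(\Psi Y,\Psi Z[1]).$$
By condition (2), it follows that every object of $\sgr A$ is isomorphic to some $\Psi Y$ with $Y\in\mathcal H$.

Given $Y\in\mathcal H$, choose $Y'\in\mathcal H$ and an isomorphism $\Psi Y\cong\Psi Y'[1]$. It lifts to an exact sequence $0\to Y'\to P\to Y\to0$ with $\Psi P=0$. By the formula for $\Ext^1$, the object $P$ is projective and injective. Dually, $Y$ embeds into such an object. So $\mathcal H$ is a Frobenius category whose projective objects are those killed by $\Psi$. The induced triangle functor $\underline{\mathcal H}\to\sgr A$ is dense and bijective on $\Ext^1$, hence an equivalence.

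Finally, let $P$ be the projective cover of $L_1\oplus\dots\oplus L_t$ in $\mathcal H$. Then $\mathcal H\simeq\mathrm{gr}\,B$ for $B=\big(\bigoplus_w\Hom(P\sh w,P)\big)^{op}$. This algebra is finite-dimensional because $P$ has finite length.
\end{proof}

\begin{Thm}\label{sms}
Let $R$ be a basic algebra and let $A=R\ltimes DR$, with $DR$ in degree $1$. Every graded simple-minded system in $\sgr A$ has exactly $|R|$ members.
\end{Thm}

\begin{proof}
We have $a(A)=|R|$, and $DA\cong A\sh{-1}$ as graded bimodules. So $\nu Z\cong Z\sh{-1}$ for every graded $A$-module $Z$. Given a system with $t$ members, take $B$ as in Lemma \ref{realize}. On objects of the stable category we have $\nu=\tau\Omega^{-2}$, and this is preserved by the equivalence. Hence $\nu L\cong L\sh{-1}$ for every graded simple $B$-module $L$, and so $a(B)=t$. By Proposition \ref{parameter}, $t=|R|$.
\end{proof}

\section{The Auslander--Smal\o{} conjecture}

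Let $R$ be a basic algebra, let $\sX$ be a contravariantly finite resolving subcategory of $R$-mod, and let $\sY=\sX^\perp$. Let $T$ be the basic module with $\add T=\sX\cap\sY$ (Lemma \ref{finite}). Put
$$S=\End_R(T)^{op},\qquad\HH=\Hom_R(T,-),\qquad\EE=DT\otimes_R-=D\Hom_R(-,T).$$
By Proposition \ref{facts}(1), every $Y\in\sY$ has a resolution $T_\bullet\to Y$ by modules in $\add T$ with all kernels in $\sY$. It stays exact under $\Hom(X,-)$ for $X\in\sX$. Dually, every $X\in\sX$ has a coresolution $X\to T^\bullet$ with all cokernels in $\sX$.

The next lemma says that $T$ is a good Wakamatsu tilting module in the sense of \cite{We}.

\begin{Lem}\label{good}
Let $X\in\sX$ and $Y\in\sY$.
\begin{itemize}
\item[(1)] $\HH$ is an exact equivalence from $\sY$ onto a contravariantly finite resolving subcategory $\sU$ of $S$-mod. Moreover $T\otimes_S\HH Y\cong Y$. In particular $T\otimes_SDT\cong DR$.
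\item[(2)] $\Hom_R(Z,X)\cong\Hom_S(\EE Z,\EE X)$ for every $R$-module $Z$.
\item[(3)] $\Hom_S(\HH Y,\EE X)\cong D\Hom_R(X,Y)$.
\item[(4)] $\EE$ is an exact equivalence from $\sX$ onto $\sU^\perp$, with exact quasi-inverse $\Hom_S(DT,-)$.
\end{itemize}
All these isomorphisms are natural.
\end{Lem}

\begin{proof}
(1) The subcategory $\sY$ is contravariantly finite by Proposition \ref{facts}(3), and $T$ is a projective generator of it. So Lemma \ref{embed} applies. The map $T\otimes_S\HH Y\to Y$ is bijective for $Y\in\add T$, and hence in general by using $T_\bullet$. Finally $DR\in\sY$ and $\HH(DR)=DT$.

(2) This is clear for $X\in\add T$. The general case follows by using $T^\bullet$, which stays exact under $\EE$.

(3) The complex $\HH T_\bullet$ is a projective resolution of $\HH Y$, and $\Hom_S(\HH T_\bullet,\EE X)\cong D\Hom_R(X,T_\bullet)$. This gives (3), and it also shows that $\EE X\in\sU^\perp$.

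(4) It remains to show that every $K\in\sU^\perp$ lies in $\EE\sX$. The Ext-injective modules of $\sY$ are the injective modules, so $\sU\cap\sU^\perp=\add DT$. Hence $K$ has a resolution by modules in $\add DT$ which stays exact under $\Hom(U,-)$ for all $U\in\sU$. By (2), this resolution is $\EE P_\bullet$ for a complex $P_\bullet$ of projective $R$-modules.

Taking $U=DT$ shows that $P_\bullet$ is a projective resolution of some module $X$. Then $\EE X\cong K$. Taking $U=\HH Y$ and using (3) shows that $\Ext^i(X,Y)=0$ for $i>0$. So $X\in{}^\perp\sY=\sX$. The quasi-inverse is $\Hom_S(DT,-)$ by (2), and it is exact because $DT\in\sU$.
\end{proof}

Let $A=R\ltimes DR$ be graded as in Theorem \ref{sms}. Let $Z$ be an $S$-module. By Lemma \ref{good} and Proposition \ref{facts}(1), we can choose an exact sequence
\begin{equation}\label{presentation}
0\to\EE X\xrightarrow{\;u\;}\HH Y\to Z\to0,\qquad X\in\sX,\ Y\in\sY.
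\end{equation}
Let $M(Z)$ be the graded $A$-module with $X$ in degree $0$ and $Y$ in degree $1$, on which $DR$ acts by the map
$$DR\otimes_RX\cong T\otimes_S\EE X\to Y$$
adjoint to $u$. By Lemma \ref{good}, homomorphisms between two such modules are the same as commutative squares between the corresponding maps $u$. For a projective $R$-module $P$, the isomorphism $\EE P\cong\HH(\nu P)$ is a sequence \eqref{presentation} with $Z=0$. The corresponding graded module is the projective module $\hat P=A\otimes_RP$.

\begin{Lem}\label{homs}
For $S$-modules $Z$ and $Z'$, with any choices of \eqref{presentation},
$$\sHom\big(M(Z),M(Z')\sh w\big)\cong\begin{cases}\Hom_S(Z,Z'),&w=0,\\0,&w\ne0.\end{cases}$$
The isomorphism for $w=0$ is compatible with composition. In particular, $M(Z)$ is well defined in $\sgr A$ up to isomorphism.
\end{Lem}

\begin{proof}
Write $M=M(Z)$ and $M'=M(Z')$, the latter given by $u'\colon\EE X'\to\HH Y'$. For $|w|\ge2$ there are no nonzero maps, because the supports are disjoint.

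Let $w=1$. A map $M\to M'\sh1$ is given by some $f\colon Y\to X'$. Since $M$ vanishes in degree $2$, the composite $DR\otimes Y\to DR\otimes X'\to Y'$ is zero. By adjunction $u'\circ\EE f=0$. So $\EE f=0$, and $f=0$ by Lemma \ref{good}(2).

Let $w=-1$. A map $M\to M'\sh{-1}$ is given by some $f\colon X\to Y'$. Embed $Y$ into an injective module $\nu P$. This extends to a map $M\to\hat P$, whose component $j\colon X\to P$ in degree $0$ makes $\EE j$ injective. By Lemma \ref{good}(3), the map $\Hom(P,Y')\to\Hom(X,Y')$ is surjective. So $f$ factors through $j$, and the given map factors through $\hat P$.

Let $w=0$. Passing to cokernels gives a map $\Hom(M,M')\to\Hom_S(Z,Z')$. It is surjective because $\Ext^1(\HH Y,\EE X')=0$. A square in its kernel comes from a diagonal map $\HH Y\to\EE X'$. Let $P\to X'$ be a projective cover. The kernel of $\EE P\to\EE X'$ lies in $\sU^\perp$, so the diagonal map factors through $\EE P$. Hence the square factors through $\hat P$.

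Conversely, a map which factors through $\hat P$ induces zero on cokernels. A map which factors through $\hat P\sh v$ with $v\ne0$ is zero. For $v=1$ this follows from the case $w=1$, and for other $v$ it holds because $M'$ vanishes in degree $v$.
\end{proof}

\begin{Thm}\label{resolving}
Let $\sX$ be a contravariantly finite resolving subcategory of $R$-mod, and let $\add T=\sX\cap\sX^\perp$. Then $|T|=|R|$.
\end{Thm}

\begin{proof}
We may assume that $R$ and $T$ are basic. We show that the objects $M(L)$, where $L$ runs through the $|T|$ simple $S$-modules, form a graded simple-minded system in $\sgr A$. The theorem then follows from Theorem \ref{sms}. Condition (1) of the definition is Lemma \ref{homs}.

Let $\mathcal F$ be the class of iterated extensions of the objects $M(L)\sh w$. Apply Proposition \ref{facts}(2) to $\sU$. Together with Lemma \ref{good}, it shows that an exact sequence of $S$-modules gives, for suitable choices of \eqref{presentation}, an exact sequence of the corresponding graded $A$-modules. So $M(Z)\in\mathcal F$ for all $Z$.

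Regard $R$-modules as graded $A$-modules concentrated in degree $0$. For $Y\in\sY$ we have $M(\HH Y)=Y\sh1$, so $Y\in\mathcal F$. For $X\in\sX$, take an exact sequence $0\to X_1\to P\to X\to0$ with $P$ projective. The sequence $0\to\EE X_1\to\HH(\nu P)\to\EE X\to0$ shows that $M(\EE X)$ is the kernel of $\hat P\to X$. So $X[-1]\in\mathcal F$.

Every $R$-module $Z$ fits into an exact sequence $0\to Z\to Y\to X\to0$ with $Y\in\sY$ and $X\in\sX$. The resulting triangle $X[-1]\to Z\to Y\to X$ shows that $Z\in\mathcal F$. Finally, every graded $A$-module is an iterated extension of its homogeneous components. This proves condition (2).
\end{proof}

\begin{Thm}\label{main}
Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field. Let $\sC$ be a functorially finite subcategory of $\Lambda$-mod which is closed under extensions. Then $\np(\sC)$ is finite if and only if $\nj(\sC)$ is finite, and in this case $\np(\sC)=\nj(\sC)$.
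\end{Thm}

\begin{proof}
Suppose that $\np(\sC)$ is finite, and let $P$ be the sum of the indecomposable Ext-projective modules. By Lemma \ref{enough}, $P$ is a projective generator of $\sC$. Lemma \ref{embed} identifies $\sC$ with a contravariantly finite resolving subcategory $\sX$ over $R=\End(P)^{op}$, and this identification preserves $\Ext^1$. By Lemma \ref{finite} and Theorem \ref{resolving},
$$\nj(\sC)=\nj(\sX)=|R|=\np(\sC).$$
If $\nj(\sC)$ is finite, apply this to the subcategory $D\sC$ of $\Lambda^{op}$-mod.
\end{proof}

\section{Self-orthogonal modules and fractional Brauer configuration algebras}

A module $M$ is \emph{self-orthogonal} if $M\in{}^\perp M$. The modules in ${}^\perp R$ are called \emph{semi-Gorenstein-projective}. Ringel and Zhang \cite{RZ} showed that they need not be Gorenstein-projective.

\begin{Cor}\label{homological}
Let $R$ be an algebra.
\begin{itemize}
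\item[(1)] If $M$ is self-orthogonal and ${}^\perp M$ is contravariantly finite, then $|M|\le|R|$. If $M$ is in addition a generator, then it is projective.
\item[(2)] If ${}^\perp R$ is contravariantly finite, then every semi-Gorenstein-projective module is Gorenstein-projective. In particular, a module $Z$ with $\Ext^i(Z,R)=0$ for all $i\ge0$ is zero.
\end{itemize}
\end{Cor}

\begin{proof}
(1) The subcategory $\sX={}^\perp M$ is resolving, and $M\in\sX\cap\sX^\perp$. Apply Theorem \ref{resolving}.

(2) For $\sX={}^\perp R$ we have $R\in\sX\cap\sX^\perp$, so Theorem \ref{resolving} gives $\sX\cap\sX^\perp=\add R$. Hence every module in $\sX$ has a coresolution by projective modules with all cokernels in $\sX$, and so it is Gorenstein-projective. A module $Z$ as in the last statement embeds into a projective module and satisfies $\Hom(Z,R)=0$.
\end{proof}

By \cite{O}, the finiteness hypothesis in (1) cannot be dropped.

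\begin{Cor}\label{selfinj}
Let $A$ be self-injective and let $\sX$ be a contravariantly finite resolving subcategory of $A$-mod.
\begin{itemize}
\item[(1)] $\sX\cap\sX^\perp=\add A$, and $\sX$ is closed under $\Omega^{-1}$. Thus $\sX$ is a thick subcategory.
\item[(2)] If $A$ is connected and symmetric, then $\sX=\add A$ or $\sX=A$-mod.
\end{itemize}
\end{Cor}

\begin{proof}
(1) Put $\sY=\sX^\perp$. Since $A\in\sX\cap\sY$, Theorem \ref{resolving} gives $\sX\cap\sY=\add A$. So every module in $\sX$ embeds into a projective module with cokernel in $\sX$.

(2) Let $X\in\sX$ and $Y\in\sY$. By (1), we have $\sHom(X,Y[i])=0$ for all $i\in\Z$. Since $A$ is symmetric, $\sHom(Y,X[i])\cong D\sHom(X,Y[-i-1])=0$ as well. So in an exact sequence $0\to Y\to X\to Z\to0$ the first map is stably zero, and $Z\cong X\oplus Y[1]$ in the stable category.

It follows that every simple module lies in $\sX$ or in $\sY$, and there are no nonsplit extensions between simple modules of the two kinds. As $A$ is connected, all simple modules lie in one of the two subcategories. That subcategory is then $A$-mod.
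\end{proof}

Let $E$ be a finite fractional Brauer configuration of type S. By \cite[Section 5]{LL}, its algebra $A_E$ is Frobenius, and it is symmetric if $E$ has integral fractional degree. We obtain the following.

\begin{Cor}
Every contravariantly finite resolving subcategory of $A_E$-mod is thick. If $A_E$ is connected and $E$ has integral fractional degree, then the only such subcategories are $\add A_E$ and $A_E$-mod. In particular, this holds for every connected Brauer configuration algebra.
\end{Cor}

The last example shows that fractional degrees do allow further subcategories.

\begin{Ex}
In the notation of \cite{LL}, let $E=\Z/3$ with $g\cdot i=i+1$, let both partitions be trivial, and let the degree be $2$. The fractional degree is $2/3$. The algebra $A_E$ is the self-injective Nakayama algebra with three simple modules and Loewy length three.

For a simple module $L$ we have $\Omega^2L\cong L$ and $\Ext^1(L,L)=0$. So $L$ and $\Omega L$ are orthogonal bricks in the stable category, and $\Omega$ interchanges them. Hence
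$$\sX=\add(A_E\oplus L\oplus\Omega L)$$
is a functorially finite thick subcategory which differs from $\add A_E$ and from $A_E$-mod. It has five indecomposable modules. Its indecomposable Ext-projective modules and its indecomposable Ext-injective modules are both the three indecomposable projective modules.
\end{Ex}

\begin{thebibliography}{99}

\bibitem{AIR} T. Adachi, O. Iyama and I. Reiten, $\tau$-tilting theory. Compos. Math. 150 (2014).

\bibitem{A} M. Auslander, Representation dimension of Artin algebras. Queen Mary College Mathematics Notes, 1971.

\bibitem{AR} M. Auslander and I. Reiten, Applications of contravariantly finite subcategories. Adv. Math. 86 (1991).

\bibitem{AS} M. Auslander and S. O. Smal\o, Almost split sequences in subcategories. J. Algebra 69 (1981).

\bibitem{CP} J. A. Campbell and K. Ponto, Iterated traces in 2-categories and Lefschetz theorems. Algebr. Geom. Topol. 22 (2022).

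\bibitem{DP} A. Dold and D. Puppe, Homologie nicht-additiver Funktoren. Anwendungen. Ann. Inst. Fourier 11 (1961).

\bibitem{E} H. Enomoto, Maximal self-orthogonal modules and a new generalization of tilting modules. Preprint, 2023.

\bibitem{GG} R. Gordon and E. L. Green, Graded Artin algebras. J. Algebra 76 (1982).

\bibitem{H} D. Happel, Hochschild cohomology of finite-dimensional algebras. Lecture Notes in Math. 1404, Springer, 1989.

\bibitem{Ka} D. Kaledin, Witt vectors as a polynomial functor. Selecta Math. 24 (2018).

\bibitem{KL} S. Koenig and Y. Liu, Simple-minded systems in stable module categories. Q. J. Math. 63 (2012).

\bibitem{KS} H. Krause and \O. Solberg, Applications of cotorsion pairs. J. London Math. Soc. 68 (2003).

\bibitem{Le} H. Lenzing, Nilpotente Elemente in Ringen von endlicher globaler Dimension. Math. Z. 108 (1969).

\bibitem{LL} N. Li and Y. Liu, Fractional Brauer configuration algebras I: definitions and examples. arXiv:2406.11468.

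\bibitem{O} OpenAI, An explicit counterexample to the Auslander--Reiten conjecture. Preprint, 2026, github.com/openai/math.

\bibitem{RR} J. Rickard and R. Rouquier, Stable categories and reconstruction. J. Algebra 475 (2017); arXiv:1008.1976.

\bibitem{Ri} C. M. Ringel, The category of modules with good filtrations over a quasi-hereditary algebra has almost split sequences. Math. Z. 208 (1991).

\bibitem{RZ} C. M. Ringel and P. Zhang, Gorenstein-projective and semi-Gorenstein-projective modules. Algebra Number Theory 14 (2020).

\bibitem{Sm} S. O. Smal\o, Torsion theories and tilting modules. Bull. London Math. Soc. 16 (1984).

\bibitem{T} R. Takahashi, Contravariantly finite resolving subcategories over commutative rings. Amer. J. Math. 133 (2011).

\bibitem{Wa} T. Wakamatsu, Stable equivalence for self-injective algebras and a generalization of tilting modules. J. Algebra 134 (1990).

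\bibitem{We} J. Wei, Repetitive equivalences and tilting theory. Nagoya Math. J. 243 (2021).

\bibitem{Wi} G. V. Wilson, The Cartan map on categories of graded modules. J. Algebra 85 (1983).

\end{thebibliography}

\end{document}
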